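# Pinch-off singularities for the free boundary Navier–Stokes equations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a two-dimensional viscous drop can break into two drops in finite time, without surface tension and without external force. The initial data can be taken of class $C^n$ for any prescribed $n$, and the interface is a simple closed curve up to the time of breakup.

## 1 Introduction

We show that a regular solution of the 2D free boundary Navier–Stokes equations can lose its connectedness in finite time. A bridge of fluid shrinks to a point, and one drop becomes two.

Castro, Córdoba, Fefferman, Gancedo and Gómez-Serrano [3] proved that these equations form splash singularities, in which two arcs of the interface meet across the vacuum. Nothing singular happens inside the fluid during a splash, and a square root map turns the solution into a regular one. Here the two arcs meet across the fluid. The velocity gradient and the curvature blow up, so the singularity lies beyond the reach of local existence theory.

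The fluid fills a bounded region $\Omega(t)\subset\mathbb R^2$ surrounded by vacuum. With $\mathbb T(u,p)=2\mathbb Du-pI$ and $2\mathbb Du=\nabla u+\nabla u^T$, the equations are

$$
\begin{aligned}
&\partial_tu+u\cdot\nabla u=\operatorname{div}\mathbb T(u,p),\quad \operatorname{div}u=0&&\text{in }\Omega(t),\\
&\mathbb T(u,p)\,\mathbf n=0,\quad \text{normal velocity of }\partial\Omega(t)=u\cdot \mathbf n&&\text{on }\partial\Omega(t).
\end{aligned}\tag{1.1}
$$

**Definition 1.1.** A solution defined for $0\le t<t_*$ *pinches off* at time $t_*$ if:

1. $\partial\Omega(t)$ is a simple closed curve for every $t<t_*$;
2. $\Omega(t)$ is divided into two parts by an arc whose length tends to zero as $t\to t_*$;
3. the closures of the two parts converge to closed Jordan domains with exactly one common point.

Fix a smooth nonincreasing function $k_*$ that equals $1$ for $t\le0$, is positive for $t<1$, vanishes for $t\ge1$, and satisfies $|k_*^{(j)}|\le C_jk_*^{9/10}$ for all $j$. For instance, $k_*=e^{-1/(1-t)}$ just before $t=1$ will do.

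**Theorem 1.2.** *For every integer $n\ge3$ there is a solution of (1.1) on $0\le t<1$, with interface and velocity of class $C^n$, that pinches off at $t=1$. More precisely, there is $\varepsilon_2>0$ such that, with $k=\varepsilon_2k_*$ and $w=e^{-1/k}$:*

1. *The dividing arc has length comparable to $w(t)$, and the two parts are exchanged by $x\mapsto-x$.*
2. *The two limiting drops are $C^1$ domains close to the unit discs centred at $(0,\pm1)$.*
3. *The velocity is uniformly bounded. At $t=1$ it has different limits at the common point from the two drops.*
4. *For some $c>0$, $\sup|\nabla u(t)|\ge ck/w$ and the maximal curvature of $\partial\Omega(t)$ is at least $c/w^2$.*

The data depend on $n$, and we do not obtain $C^\infty$ data. We make no claim of stability.

**The mechanism.** Take two tangent unit discs, each rotating rigidly counterclockwise with small angular speed $\varepsilon$. Each solves (1.1), and they slide on one another at the origin. Join them by a bridge of half-width $w$.

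At scale $w$ the fluid looks like the plane slit along $(-\infty,-w]$ and $[w,\infty)$. This domain carries a Stokes flow in which the faces of the slits slide with speed $\varepsilon U$, where $U=k\operatorname{arccosh}(|x_1|/w)$ and $k=1/\log(1/w)$. Particles run into each tip along one face and leave along the other. The bridge transmits a force of order $\varepsilon k$, so the discs hardly feel it. Three observations lead to the theorem.

- The rotation keeps the slits open. Their half-width satisfies $\partial_{x_1}(Ux_2)\approx x_1$, so each tip is a parabola whose radius of curvature is of order $w^3/k^2$.
- If the bridge is tilted by a small angle $\alpha$ relative to the force it transmits, then $w'\approx C_*\varepsilon k\alpha$ with $C_*>0$. A minute tilt therefore makes $w$ follow a prescribed law.
- The tilt is governed by the shape of the surface arriving at the tips.

Accordingly we prescribe $w(t)$ and integrate the kinematic condition away from the tips, backwards in time on the incoming faces. The velocity is found forwards in time. The initial interface is an output of the resulting fixed point problem. We solve that problem with $k\ge k_0>0$, uniformly in $k_0$, and then let $k_0\to0$.

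**Organization.** Section 2 transforms the equations to a fixed domain, and Section 3 defines the norms. Section 4 states the linear estimates, and Section 5 contains the fixed point argument. Section 6 shows that the interface does not touch itself, and Section 7 completes the proof. The linear estimates are proved in Appendix A, and the two propositions of Section 5 in Appendix B.

**Earlier work.** Local existence for (1.1) goes back to Solonnikov [17] and, for a layer, to Beale [2]. Besides [3], viscous splashes were constructed by Coutand and Shkoller [5] and, with surface tension, by Giga and Gu [12].

Capillary breakup of three-dimensional threads has a well developed asymptotic theory [8, 9]. Córdoba, Córdoba, Fefferman and Fontelos [4] excluded the uniform collapse of a filament. In two dimensions, unforced viscous sheets are generally expected not to rupture. Fontelos, Kitavtsev and Taranets [10] proved this for the thin sheet model without surface tension. Our bridge is not slender, so that model does not apply to it. Howison and Richardson [15] found cusps in Stokes flow driven by a sink. We know of no published proof of pinch-off for (1.1).

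Several of our tools come from earlier work.

- Solving on a surface that need not embed in the plane, and examining the embedding afterwards, is an idea of [3].
- We use the complex variable theory of free surface Stokes flow of Hopper [14] and Richardson [16]. Our reference domain is a modification of the one Hopper used for coalescing cylinders.
- The cancellation (A.6) below is a linearized relative of the conservation laws in [6, 7].
- The proof of Lemma 4.1 uses the operator of Friedrichs [11], which has finite rank on a quadrature domain; see [13] for such domains.

## 2 Equations: transformation to a fixed domain

Let $m=\max(20,n+3)$ and $\eta=1/(100m)$. We shall choose, in this order, $M$ large and then $\varepsilon$, $\varepsilon_1$, $\varepsilon_2$ small.

Constants in $\lesssim$, $\approx$ and $O(\cdot)$ depend only on $m$ and $k_*$. The constant $C_M$ may also depend on $M$, and $C_\varepsilon$ on $M$ and $\varepsilon$. A quantity is $o(1)$ if it can be made arbitrarily small by the choice of $\varepsilon_1$ and then $\varepsilon_2$. Thus $C_\varepsilon\varepsilon_1^2$ is $o(\varepsilon_1)$, and so is anything that tends to zero with $\varepsilon_2$.

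Until Section 7 we work on $I=[-2,2]$ with

$$k=k_0+\varepsilon_2k_*,\qquad L=1/k,\qquad w=e^{-L},\qquad a_*=\frac{w}{2k},$$

where $0<k_0\le\varepsilon_2$. *All estimates are uniform in $k_0$.* Note that $|k^{(j)}|\lesssim k^{9/10}$. We fix an even cutoff $\chi\in C_c^\infty(-2,2)$ with $0\le\chi\le1$ and $\chi=1$ on $[-1,1]$.

### 2.1 The reference domain

Identify $\mathbb R^2$ with $\mathbb C$ and put

$$\Sigma=\{\zeta=\sigma+i\tau:0\le\tau\le\pi\}\cup\{\pm\infty\},\qquad R=\sinh\zeta,\qquad b=\frac{\cosh\zeta}{1-iR}.$$

The map $b$ identifies $\Sigma$ with the closed unit disc, and $\zeta\mapsto i\pi-\zeta$ with $b\mapsto-b$. Positions and velocities are always odd under this involution, and pressures are even. Boundary formulas are written on $\tau=0$ and extended by parity.

For a function $a(t)$ with $|a/a_*-1|\le1/2$, set $\tilde a=a-w/2$ and

$$z=\frac{w\cosh\zeta}{1-iwR/2}+\tilde awb,\qquad S=\frac{w\cosh\zeta}{1+iwR/2}+\frac{\tilde aw}{b}.\tag{2.1}$$

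Then $\bar z=S$ on $\partial\Sigma$. The poles of $S$ are $i\pi/2$ and the two points $\zeta_\pm$ where $R=2i/w$. Moreover

$$z'=\frac{w(R+iw/2)}{(1-iwR/2)^2}+\frac{i\tilde aw}{1-iR}=\frac{w(R+ia)}{(1-iwR/2)^2}\,(1+O(a)),\qquad z'(0)=iaw.\tag{2.2}$$

The tips are $\zeta=0$ and $\zeta=i\pi$, and $a$ measures their opening. For $\sigma>0$ we have $z=z_\natural+O(w)$, where $z_\natural=2we^\zeta/(4-iwe^\zeta)$ maps the strip onto the disc $|x-i|<1$.

We use the weights

$$r=\min(1,w\cosh\sigma),\qquad s=\min(1,|R|+a_*),\qquad \rho=\min\Big(1,\frac{w\cosh\sigma}{k\sqrt{1+\sigma^2}}\Big),$$

together with $V=r/\rho$ and $\ell=\log(2/r)$. The local length scale is $rs^2$. We have $k\lesssim V\lesssim1$, $1/V\lesssim\ell\lesssim L$, and $\rho=2a_*$ at $\sigma=0$. The sliding speed is

$$U=\chi(4r)\,k\sigma+(1-\chi(4r))\operatorname{sgn}\sigma .$$

### 2.2 The transformed system

Our time derivative is $Z=\partial_t+L'(1-\chi(\sigma))\operatorname{sgn}(\sigma)\,\partial_\sigma$. It annihilates $we^\zeta$ for $\sigma\ge2$. On the boundary define

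$$\theta=\int_0^\sigma\frac{wR\,d\sigma}{k\sigma(1+w^2R^2/4)},\qquad D=\varepsilon^{-1}Z+\mathsf v,\qquad T=\mathsf vz .$$

Here $\mathsf v$ is the tangent field equal to $(1-Z\theta/\varepsilon)\partial_\theta$ for $r\le1/8$ and to the counterclockwise unit speed field of $z_\natural$ for $r\ge1/4$. It is a convex combination of the two in between, and it is invariant under the involution. In the coordinates $(\theta,t)$ we thus have $D=\varepsilon^{-1}\partial_t+\partial_\theta$ for $r\le1/8$. We extend $\mathsf v$ smoothly into $\Sigma$, independently of $\tau$ near the boundary where $r\le1/8$.

Write the physical velocity and pressure as $\varepsilon u$ and $\varepsilon p$. We look for an immersion $X(\cdot,t):\Sigma\to\mathbb C$ and for $u=iX+v$ such that

$$Zv+N=\operatorname{div}_x\mathbb T(v,p),\quad \operatorname{div}_xv=0,\quad \mathbb T(v,p)\mathbf n|_{\partial\Sigma}=0,\tag{2.3}$$

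$$DX=u\quad\text{on }\partial\Sigma.\tag{2.4}$$

Here $N=(\varepsilon u-ZX)\cdot\nabla_xv+i\varepsilon u$, and $x=X$ serves as a local coordinate. If $X$ is injective, this gives a solution of (1.1).

### 2.3 Explicit Stokes flows

Suppose that

$$\varphi_{\bar x}=0,\qquad A_x=\operatorname{Re}\varphi_x=-p/2.\tag{2.5}$$

Then $u=\varphi-A$ is divergence free, and the traction across an arc is $-2i\,dA$. Hence $(u,p)$ is a Stokes flow, stress free wherever $A$ is constant along the boundary. The system is unchanged if $X,\varphi,A$ are multiplied by a common complex constant.

For $X=z$, odd holomorphic functions $\varphi_1,\psi_1$ give the solution

$$\varphi=\varphi_1+\kappa b,\qquad 2A=\varphi-\overline{\psi_1}-\kappa/\bar b+(z-\bar S)\overline{\varphi_z},\qquad \kappa=-\tilde aw\,\overline{\varphi_z(i\pi/2)}.\tag{2.6}$$

The choice of $\kappa$ removes the pole at $i\pi/2$, so the solution is smooth for $r\le1/2$. On the boundary $2A=\varphi_1-\overline{\psi_1}$.

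For $c\in\mathbb C$, the *sliding flow* $(\varphi^c,A^c,u^c,p^c)$ corresponds to $\varphi_1=ck(\zeta-i\pi/2)$ and $\psi_1=\bar ck(\zeta-i\pi/2)$. It is real-linear in $c$, and $A^c=\mp i\pi ck/2$ on $\tau=0,\pi$. So it transmits the force $2\pi kc$ through the bridge. Also

$$u^c|_{\partial\Sigma}=ck\sigma+\kappa^cb,\qquad \kappa^c=-i\tilde a\bar ck+O(a^2k|c|).\tag{2.7}$$

Let $Q^c=\chi(4r)\varphi^c_z$, and let $P_\pm$ be the projections on positive and negative powers of $b$. A displacement $\xi$ of the boundary will be shown to change the boundary velocity by approximately

$$\mathcal K^c\xi=Q^c\xi+P_+\Theta,\qquad \Theta=-4i\,\operatorname{Re}(Q^c)\operatorname{Im}(\xi\bar T)/\bar T.\tag{2.8}$$

## 3 Definitions of the spaces and auxiliary lemmas

### 3.1 The norms

Give $\Sigma$ the metric $|dz|/(rs^2)$, computed with $a=a_*$ and with smooth equivalents of $r$ and $s$. The symbols $\nabla$ and $L^2$ refer to this metric, $L^2(dx)$ refers to physical area, and vector fields act by Lie derivative.

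The sets $\{rs\approx2^{-j}\}$ are the *patches*. They form a chain from the tips to the discs, each meets the boundary, and they have uniformly bounded geometry. We write $\|\cdot\|_{\mathcal A}$ for the $L^2$ norm on a patch $\mathcal A$. Put

$$\beta_j=1-(j+1)\eta^2\ \ (j<m),\qquad\beta_m=\tfrac15,\qquad\delta_j=\tfrac7{10}+(m-j)\eta,\qquad \omega_j=\rho^{1/5}\min(1,\rho/\varepsilon)^{\beta_j-1/5}.$$

For a weight $\varpi$ that is a product of powers of $r,s,\rho,\ell$, define

$$\|F\|_\varpi=\sum_{i+j\le m}\Big\|\frac{\nabla^iZ^jF}{\varpi\,\omega_js^{\delta_j}}\Big\|_{L^2(\Sigma\times I)}.$$

For boundary functions, $|F|_\varpi$ is defined in the same way, with the $H^{1/2}$ norm on each patch in place of the $L^2$ norm. For functions of time we use

$$\|\alpha\|_{\rm tip}=\sum_{j\le m}\big\|\alpha^{(j)}/\omega_j|_{\sigma=0}\big\|_{L^2(I)},\qquad \|\alpha\|^+_{\rm tip}=\|\alpha\|_{\rm tip}+\|a_*\alpha'/\varepsilon\|_{\rm tip},$$

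$$\|\mu\|_{\mathcal H}=\|\mu\|_{H^m(I)}+[\mu^{(m)}],\qquad [\mu]^2=\sum_{h=2^{-j}\le1}h^{-7/5}\iint_{|t-t'|\le h,\ a_*(t)\le h}|\mu(t)-\mu(t')|^2\,dt\,dt'.$$

The *tip value* $g^0(t)$ of a boundary function $g$ is its mean with weight $\chi(\sigma/a_*)$. We set

$$|g|_*=\|g^0/k\|_{\rm tip}+|g-g^0\chi(\sigma)|_V .$$

From now on $\|a-a_*\|_{\rm tip}^+\le\varepsilon_1$. Since $\beta_j<1$, we have $\|a_*\|^+_{\rm tip}=o(\varepsilon_1)$.

### 3.2 Auxiliary lemmas

A function $c(\zeta,t,a)$ is a *coefficient of size $\varpi$* if $|\nabla^ic|\lesssim\varpi$ and

$$|\nabla^iZ^jc|\le o(1)r^{-\eta^3}\varpi\quad(j\ge1),\qquad |\nabla^iZ^j(a\partial_a)^lc|\lesssim L^C\varpi\,a/s\quad(l\ge1),$$

where $Z$ acts at fixed $a$.

The explicit functions of Section 2 are coefficients. Indeed, for $r\le\sqrt w$ a derivative $Z$ costs at most a power of $L$. For $r\ge\sqrt w$, the function $we^{|\sigma|}$ is $Z$-invariant and $k|\sigma|=1+k\log(we^{|\sigma|})$. In particular $z,\nabla z,T,\nabla u^1,Q^1$ have sizes $r,rs^2,Vs,Vs,1/(\rho s)$, and the inverses of $\nabla z$ and $T$ have the reciprocal sizes.

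The function $k$ has size $V$, and also size $\varepsilon_2^{1/5}\ell^{-1/2}$. We refer to the second fact when we say that a term is small because it *carries a factor $k$*. The symbol $O(r+a)$ stands for $rc_1+ac_2$, with coefficients $c_1,c_2$ of size $1$.

**Lemma 3.1.**

1. *If $i+j\le m-3$, then*
$$|\nabla^iZ^jF|\lesssim \ell\,\varpi\,\omega_{j+1}s^{\delta_{j+1}}\|F\|_\varpi\le C_\varepsilon\varpi\rho^{0.99}s^{0.7+\eta}\|F\|_\varpi.$$
2. *If $c$ has size $\varpi'$, then $\|cF\|_{\varpi\varpi'}\lesssim\|F\|_\varpi$. The terms in which $Z$ falls on $c$ or on $a$ are $o(1)\|F\|_\varpi$, with a factor $r^{\eta^3}$ to spare. The same holds for a function $c(t)$ within $C_\varepsilon\varepsilon_1$ of $1$ in $H^m$.*
3. *$\|F_1F_2\|_{r^{1/2}\varpi}\le C_\varepsilon\|F_1\|_{1/s}\|F_2\|_\varpi$. For a function of time, $\|\alpha\|_{1/s}\lesssim\|\alpha\|_{\rm tip}$.*

*The corresponding statements hold on the boundary and for tip norms.*

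*Proof.* Along $Z$ the weights change by bounded factors in time $\ell^{-2}$. Sobolev's inequality on a patch times such an interval gives 1.

In 2, a derivative $Z$ falling on $c$ lowers the time order of $F$. This gains $s^\eta\min(1,\rho/\varepsilon)^{\eta^2}$, which absorbs $r^{-\eta^3}$.

Next consider derivatives of $a$. For $i\le m-2$ we have $|a^{(i)}|/a\le C_\varepsilon L^Cw^{-(i+2)\eta^2}$. A product of such factors loses at most $w^{-\eta/20}$, while $(a/s)s^\eta\lesssim a^\eta$. If $a^{(m-1)}$ or $a^{(m)}$ occurs, estimate it in $L^2_t$ and use 1 for $F$, which has order at most one. The worst case is $a^{(m)}$ at $s\approx a$, where the net gain is $L^Cw^{(m-3)\eta-4\eta^2}$. A function $c(t)$ is treated in the same way.

In 3, one factor has order at most $m/2$. Apply 1 to it and note that $\rho^{0.99}s^{-0.3}\lesssim r^{1/2}$. ∎

**Lemma 3.2.** *Odd functions satisfy $|g|_*\lesssim\|\nabla g\|_V$. There is a linear extension operator from the boundary such that*

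$$\|\xi\|_{rs}+\|\nabla\xi\|_{rs}+\|D\xi\|_V+\|\nabla D\xi\|_V\lesssim|\xi|_{rs}+|D\xi|_V .$$

*It also satisfies $\|\nabla F\|_\varpi\lesssim|F|_\varpi$ for $\varpi=1,V$.*

*Proof.* Apply the trace and Poincaré inequalities on each patch and sum along the chain. The sums converge because the weights increase geometrically. Oddness controls the mean on the patch containing $i\pi/2$.

For the extension, use $\int\phi(y)\xi(\sigma+\tau y)\,dy$ with a mollifier $\phi$, cut off in $\tau$. Patch this with the same formula in a chart at $\pm\infty$. The commutator of this operator with a smooth tangential vector field has order zero, which gives the bound for $D\xi$. ∎

A boundary function $e$ is *negligible* if $|e|_*=o(\varepsilon_1)$ and $|e|=o(1)r$ pointwise. A function $\alpha(t)$ is negligible if $\alpha\chi(\sigma)$ is. By Lemma 3.1 it suffices that

$$|e|_{r^{1/20}V}=o(\varepsilon_1),\qquad\text{respectively}\qquad\|w^{-1/20}\alpha/k\|_{\rm tip}=o(\varepsilon_1).\tag{3.1}$$

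**Lemma 3.3.** *The residual $h_*=U+iz+\kappa^1b-Dz$ satisfies $|h_*|_*\lesssim\varepsilon_1$, and $\operatorname{Im}h_*^0-(w-2ka)$ is negligible. Multiplication by $\rho s\,(DT/T-i-Q^1)$ has norm $o(1)$ from $|\cdot|_\varpi$ to $|\cdot|_{r^{1/20}\varpi}$.*

*Proof.* For $r\ge1/8$ we have a circle in unit rotation, up to terms that are $O(k^{9/10})$ or contain $a$. For $r\le1/8$, (2.2) gives

$$T=\Big(1-\frac{Z\theta}\varepsilon\Big)U\Big[\Big(1+\frac{iw}{2R}\Big)\frac{1+iwR/2}{1-iwR/2}+\frac{i\tilde a(1+w^2R^2/4)}{R(1-iR)}\Big].$$

The Möbius factor here equals $1+i(z-\tilde awb)\tanh\sigma$. So $h_*$ consists of two kinds of terms.

- Terms $ka$ and $wa'/\varepsilon$ times smooth bounded functions of $\sigma$. Their norm is $O(\|a\|_{\rm tip}^+)$.
- The term $iz(1-U\tanh\sigma)$, terms $O(kw)$, and the terms in which $Z$ falls on $w$, $b$ or $\theta$. Together with their derivatives these are at most $C_\varepsilon L^Cr$ for $r\le\sqrt w$, and $C_\varepsilon(k^{9/10}\ell^Cr+L^C\sqrt w)$ for $r\ge\sqrt w$. Since $V\omega_j\gtrsim r^{1-\eta^2/2}$, their norm is $o(\varepsilon_1)$.

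At $\sigma=0$, $z$ and $Zz$ are real and $T=iak$. With (2.7) this gives the tip value.

Finally, take the logarithmic derivative of $T$. The factor $U(1+ia/R)$ contributes $Q^1(1+O(r+a))$. The Möbius factor contributes $iU\coth\sigma$. The derivative $Z/\varepsilon$ contributes a multiple of $a'/(\varepsilon(R+ia))$ and a coefficient of size $o(1)r^{-\eta}$. After multiplication by $\rho s$, each discrepancy is covered by Lemma 3.1. ∎

**Lemma 3.4.** *Let $c\gtrsim M^{-2}$ be a constant. If $a_*\alpha'/\varepsilon+c\alpha=f$ and $\alpha$ vanishes near $t=-2$, then*
$$c\|\alpha\|_{\rm tip}+\|a_*\alpha'/\varepsilon\|_{\rm tip}\lesssim\|f\|_{\rm tip},\qquad c\sup|\alpha|/a_*\lesssim\sup|f|/a_* .$$

*Proof.* Differentiate the equation and use Duhamel's formula. The logarithmic derivatives of $a_*$ and of the weights are $O(L^C)$, far below the damping rate $c\varepsilon/a_*$. ∎

## 4 Solving the linear equations

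We call $X=e^\Gamma(z+\xi_1)$ *admissible* if it is smooth, $\Gamma=\Gamma(\sigma,t)$ is even in $\sigma$ and vanishes for $r\ge1/8$, and, with $\Gamma_0=\Gamma(0,\cdot)$,

$$
\begin{aligned}
&\|\Gamma_0\|_{H^m}+\|a_*\Gamma_0'/\varepsilon\|_{\rm tip}+\|\nabla\Gamma\|_s+\|\nabla D\Gamma\|_{1/\rho}\\
&\qquad+\|\xi_1\|_{rs}+\|\nabla\xi_1\|_{rs}+\|D\xi_1\|_V+\|\nabla D\xi_1\|_V\le C_M\varepsilon_1 .
\end{aligned}\tag{4.1}
$$

We also write $X=e^{\Gamma_0}(z+\xi)$. Then $\|\xi\|_{rs}+\|\nabla\xi\|_{rs}\le C_M\varepsilon_1$. By Lemma 3.1, $|\nabla\xi|\le o(1)r^{1/2}|\nabla z|$, so $X$ is an immersion. Throughout this section $X$ is admissible.

For a pair $\mathbf u=(u,p)$ put $\nabla\mathbf u=(\nabla u,rs^2p)$. For a test pair $\mathbf y=(y,q)$ put

$$\mathcal B(\mathbf u,\mathbf y)=\int(2\mathbb Du:\mathbb Dy-p\operatorname{div}y-q\operatorname{div}u)\,dx=\int B\,\nabla\mathbf u\cdot\nabla\mathbf y .$$

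The matrix $B$ is a smooth function of $\nabla X/(rs^2)$.

Fix two $Z$-invariant functionals with smooth weights supported in $\{r=1\}$. The first, $\langle u\rangle$, is a mean on the side $\sigma>0$. The second, $\Pi(u)$, is real, vanishes on fields that are constant on each side, and satisfies $\Pi(iz)\approx1$.

**Lemma 4.1.** *The problem $\mathcal B(\mathbf u,\mathbf y)+\Pi(u)\Pi(y)=\int F\cdot\nabla\mathbf y$ has a unique solution $\mathbf u=\mathcal SF$. At each time,*

$$\|\nabla\mathbf u\|_{\mathcal A}\lesssim\sum_{\mathcal A'}G(\mathcal A,\mathcal A')\|F\|_{\mathcal A'},\qquad G=\min\Big(\frac r{r'},\frac{r'}r\Big)\min\Big(\frac s{s'},\frac{s'}s\Big)^{9/10}.\tag{4.2}$$

*Moreover $\|\nabla\mathbf u\|_\varpi\lesssim\|F\|_\varpi$ for $\varpi=1,V$. Both estimates also hold with $\nabla P_\pm\Theta$ and $\nabla\Theta$ in place of $\nabla\mathbf u$ and $F$.*

In particular, if $\Theta$ satisfies (3.1), then $P_+\Theta$ is negligible. The pointwise bound follows from (4.2), since $\sum\|\nabla\Theta\|_{\mathcal A}/r=o(1)$. The same applies to the trace of $\mathcal SF$ when $\|F\|_{r^{1/20}V}=o(\varepsilon_1)$.

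Next we transplant the sliding flow to $X$. For $\lambda\in\mathbb C$, set $c=\lambda e^{-\Gamma}$ pointwise and define $\mathbf W^\lambda=(W^\lambda,\chi(4r)p^c)$ by

$$W^\lambda=\lambda U+\chi(4r)\Big(e^\Gamma\big[u^c-(1-\chi(\sigma))\kappa^cb\big]-\lambda k\sigma\Big)=\lambda U+O(k|\lambda|).$$

**Lemma 4.2.** *We have $\mathcal B(\mathbf W^\lambda,\mathbf y)=4\pi k\,\lambda\cdot\langle y\rangle+\int F^\lambda\cdot\nabla\mathbf y$, where for constant $\lambda$ with $|\lambda|=1$*

$$\|F^\lambda\|_V\le C_M\varepsilon_1,\qquad \|F^\lambda\|_{\ell^{-1/2}}+\|\rho sDF^\lambda\|_{\ell^{-1/2}}+\sum_{j=1}^{m+1}\|r^{-1/10}Z^jW^\lambda\|_{L^2(dx\,dt)}=o(\varepsilon_1).$$

*If $\lambda=\lambda(t)$ has $\|\lambda\|_{H^m}\lesssim1$ and $c=\lambda e^{-\Gamma_0}$, then the boundary velocity of $\mathbf W^\lambda-\mathcal SF^\lambda$ is*

$$\lambda U+e^{\Gamma_0}\big(\kappa^cb+\mathcal K^c\xi+\text{negligible}\big).\tag{4.3}$$

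The next estimate controls the effect of inertia.

**Proposition 4.3.** *Let $\mathbf v,f,F$ be smooth, vanish near $t=-2$, and satisfy*

$$\int Zv\cdot y\,dx+\mathcal B(\mathbf v,\mathbf y)=\int f\cdot y\,dx+\int F\cdot\nabla\mathbf y.\tag{4.4}$$

*Define $2\pi k\mu=\int_{\sigma>0}(f-Zv)\,dx$ and $\mathbf v'=\mathbf v-\mathbf W^\mu-\mathcal SF$. With $\omega=\rho^{1/5}s^{7/10}$,*

$$\|\mu\|_{L^2}+[\mu]+\Big\|\frac{\nabla\mathbf v'}{V\omega}\Big\|_{L^2}\lesssim\|\rho^{1/4}f\|_{L^2(dx\,dt)}+\Big\|\frac{\ell^{1/2}(|F|+\varepsilon\rho s|DF|)}{\omega}\Big\|_{L^2}.$$

For smooth data vanishing near $t=-2$, (4.4) has a unique smooth solution. Indeed, after the divergence is lifted, it is a parabolic equation for the stream function in the fixed spaces $H^2/\mathbb R\subset H^1/\mathbb R$. Galerkin's method, differentiation in time and elliptic regularity then apply.

The last result solves the linearized kinematic condition, up to one complex function of time.

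**Proposition 4.4.** *To each smooth boundary function $h$ supported in $|t|<2$ one can associate, linearly, a smooth boundary function $\xi_1$ and a real function $\mathcal J[h](t)$ with*

$$|\xi_1|_{rs}+|D\xi_1|_V+\|\mathcal J[h]/k\|_{\rm tip}\lesssim|h|_* .$$

*If $|h|_*\le C_M\varepsilon_1$, then for $|t|\le1$*

$$D\xi_1-i\xi_1-\mathcal K^1\xi_1=h-(h^0+\mathcal J[h])\chi(\sigma)+\text{negligible}.\tag{4.5}$$

These four results are proved in Appendix A.

## 5 Fixed point argument

A *state* is a smooth quadruple $Y=(a,\lambda,g,\hat v)$. Here $a(t)$ is real with $|a/a_*-1|\le1/2$, and $\lambda(t)-1$ is complex with support in $\operatorname{supp}\chi$. The function $g$ is defined on the boundary and $\hat v$ on $\Sigma$. We require

$$\|Y\|:=\|a-a_*\|^+_{\rm tip}+|g|_*+\varepsilon^{-1/2}\|\lambda-1\|_{\mathcal H}+\varepsilon^{1/4}\|\nabla\hat v\|_V\le\varepsilon_1 .$$

The states form a convex set. A state determines first a shape and then a flow.

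**Proposition 5.1.** *Each state determines an admissible $X$, a boundary function $e$ and a real function $e_1(t)$ such that, on the boundary and for $|t|\le1$,*

$$DX=iX+\lambda U+e^{\Gamma_0}\big(\kappa^cb+\mathcal K^c\xi+g-e-iE\chi(\sigma)\big),\qquad c=\lambda e^{-\Gamma_0},\tag{5.1}$$

$$E=\operatorname{Im}g^0+e_1-2k(a-a_*)-w(a-a_*)'/\varepsilon.\tag{5.2}$$

*Moreover $|e|_*+\|e_1/k\|_{\rm tip}\lesssim M^{-1/5}\varepsilon_1$ and $|\operatorname{Im}e^0|+|e_1|=o(1)w$.*

With this $X$, compute $N$ from the velocity $iX+W^\lambda+\hat v$. Let $(v,p)$ solve the linear problem

$$Zv-\operatorname{div}_x\mathbb T(v,p)=\chi'(t)U-\chi(t)N,\quad\operatorname{div}_xv=0,\quad\mathbb T\mathbf n|_{\partial\Sigma}=0,\quad v|_{t=-2}=0.\tag{5.3}$$

**Proposition 5.2.** *We can write $v=W^{\hat\lambda}+v^\sharp$ with $\hat\lambda=\chi(t)+\mu$, in such a way that on the boundary*

$$v=\hat\lambda U+e^{\Gamma_0}\big(\kappa^{\hat c}b+\mathcal K^{\hat c}\xi+g^\sharp\big),\qquad\hat c=\hat\lambda e^{-\Gamma_0},\tag{5.4}$$

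*and*

$$\|\mu\|_{\mathcal H}+|g^\sharp|_*\le C_M\varepsilon^{3/4}\varepsilon_1,\qquad\|\nabla v^\sharp\|_V\le C_M\varepsilon_1,\qquad|g^\sharp|\lesssim\varepsilon r .$$

Both propositions are proved in Appendix B. All the constructions are continuous in the $C^\infty$ topology.

**Theorem 5.3.** *For each $k_0$, the system (2.3)–(2.4) has a solution on $|t|\le1$ with $\nabla X,\nabla u,p\in H^m$. It satisfies (4.1), the bound $\|Y\|\le\varepsilon_1$, and the conclusions of Proposition 5.2 with $\hat\lambda=\lambda$.*

*Proof.* Define $\Phi(Y)=(a_*+a_1,\ 1+\chi(t)\mu,\ g_1,\ v^\sharp)$, where $g_1=\chi(t)(g^\sharp+e)$ and

$$wa_1'/\varepsilon+2ka_1=\chi(t)(\operatorname{Im}g_1^0+e_1),\qquad a_1(-2)=0 .$$

The right side is $O(\varepsilon w)$, so $|a_1|\lesssim\varepsilon a_*$ by Lemma 3.4. That lemma and the two propositions also give

$$\|\Phi(Y)\|\lesssim(M^{-1/5}+C_M\varepsilon^{1/4})\,\varepsilon_1 .$$

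Hence $\Phi$ maps states to states, once $M$ is large and $\varepsilon$ is small.

Suppose that $\Phi(Y)=Y$ and $|t|\le1$. Then $\hat\lambda=\lambda$ and $v=W^\lambda+\hat v$, so (5.3) is (2.3). Also $E=0$ and $g-e=g^\sharp$, so (5.1) and (5.4) give (2.4).

For fixed $k_0$ the weights are bounded above and below, so the set of states is precompact in $C^3$. Given $\delta>0$, choose a finite $\delta$-net of states. A partition of unity gives a continuous map $P$ from the states to the convex hull of the net that moves each point by at most $\delta$ in $C^3$. Brouwer's theorem applied to $P\circ\Phi$ yields a state with $\|Y-\Phi(Y)\|_{C^3}\le\delta$.

Let $\delta\to0$. The states and the functions $X,v,p,e,e_1,g^\sharp$ converge along a subsequence, weakly in their Sobolev spaces and strongly in $C^3$. The bound on $p$ needed for this is contained in Appendix B.2. The limit satisfies the fixed point relations, and the estimates persist by lower semicontinuity. ∎

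## 6 The interface does not touch itself

**Proposition 6.1.** *For the solution of Theorem 5.3, $X(\cdot,t)$ is an embedding.*

*Proof.* Write $e^{-\Gamma_0}X=z+\xi=x_1+ix_2$ on $\tau=0$. By Lemma 3.1,

$$|\xi|+|\nabla\xi|+|Z\xi|/\varepsilon\le o(1)r^{1.9}s^{1.7},\qquad |\Gamma_0'|/\varepsilon=o(1),\qquad|c-1|\le w^{0.98}.\tag{6.1}$$

The last bound also uses (B.2). Fix a small absolute constant $r_0$. On $r\ge r_0/2$ the curve is $C^1$-close to two disjoint circular arcs. On $r\le r_0$ we have $x_1>0$, so this piece does not meet its image under $x\mapsto-x$. It remains to prove that this piece is simple.

*Monotonicity.* By (2.2) and (6.1), $\partial_\sigma x_2=aw(1+o(1))$ for $|\sigma|\le2\sqrt w$. For $|\sigma|\ge\sqrt w$, $\partial_\sigma x_1$ has the sign and size of $wR$. Also $x_1$ is smaller on $|\sigma|\le\sqrt w$ than on $|\sigma|\ge2\sqrt w$. So a double point would have to join a point with $\sigma\ge\sqrt w$ to a point with $\sigma\le-\sqrt w$.

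*The gap.* Let $|\sigma|\ge\sqrt w$ and $r\le r_0$, so that $a/s\le w^{0.49}$. Identity (A.6) below, applied to $\xi$, gives $\operatorname{Im}P_+\Theta=-2k\operatorname{Im}\xi/(wR)+o(r)$. Together with $\operatorname{Re}b=1/\cosh\sigma$ and $\operatorname{Im}b=\tanh\sigma$, this yields

$$\operatorname{Im}\mathcal K^c\xi=-\frac k{wR}\operatorname{Im}\xi+o(r),\qquad\operatorname{Im}(\kappa^cb)=-\frac k{wR}\operatorname{Im}z+o(r).$$

By (5.4) and (6.1), the imaginary part of $e^{-\Gamma_0}(DX-u)=0$ therefore reads

$$\frac U{wR}\,\partial_\sigma x_2+\frac k{wR}\,x_2=w\cosh\sigma\,(1+O(\varepsilon+r_0))+U\operatorname{Im}c .$$

The left side is $\partial_\sigma(Ux_2)/(wR)$. Let $d(\sigma)=x_2(\sigma)-x_2(-\sigma)$ for $\sigma>0$. Since $RU$ is even, the term with $\operatorname{Im}c$ cancels, and

$$\partial_\sigma(Ud)=2w^2R\cosh\sigma\,(1+O(\varepsilon+r_0)).$$

At $\sigma=\sqrt w$ we have $Ud\approx kaw\sigma^2\approx w^2\sigma^2$. Hence $Ud\approx w^2R^2$ throughout, and

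$$d\gtrsim r^2s .\tag{6.2}$$

*No double point.* Suppose that $x_1(\sigma)=x_1(-\sigma')$ with $\sigma,\sigma'\ge\sqrt w$. Since $\operatorname{Re}z$ is even in $\sigma$, (6.1) gives $|\sigma-\sigma'|\le o(1)r^{0.9}s^{0.7}$. As $|\partial_\sigma x_2|\lesssim r^{1.9}$,

$$|x_2(-\sigma)-x_2(-\sigma')|\le o(1)r^{2.8}s^{0.7}=o(1)r^2s .$$

So the vertical distance between the two faces is $\gtrsim r^2s$, and the boundary curve is simple. An immersion of the disc with a simple boundary curve is an embedding, because the number of preimages of a point is the winding number of the curve around it. ∎

## 7 Closing the bridge

*Proof of Theorem 1.2.* Let $k_0\to0$. On every interval $[0,t_1]$ with $t_1<1$ the weights have positive limits, so $\nabla X,\nabla u,p$ are bounded in $H^m(\Sigma\times[0,t_1])$. A diagonal subsequence converges to a solution on $[0,1)$ with $k=\varepsilon_2k_*$ and $X,u\in C^{m-2}$. It obeys the same estimates, so Section 6 applies to it. Thus $\Omega(t)=X(\operatorname{int}\Sigma,t)$, with velocity $\varepsilon u$, solves (1.1).

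The arc $X(\{\sigma=0\},t)$ has length comparable to $w$. It separates $X(\{\sigma>0\},t)$ from its negative.

Use the coordinate $z_\natural$ on $\sigma>0$. Away from the origin, $X$, $\nabla X$ and $u$ are Lipschitz in $t$, and so is $\Gamma_0$. Therefore they converge as $t\to1$. Since $|\nabla\xi|\le o(1)r^{1/2}|\nabla z|$, the limit of $X$ is a $C^1$ map of the closed disc $|z_\natural-i|\le1$ that is close to the identity and fixes $0$. Its image is a $C^1$ Jordan domain. By the lower bound on the distance between the faces, it meets its negative only at $0$. This proves pinch-off and statements 1 and 2.

By Proposition 5.2 and Lemma 3.1, $u=\lambda U+O(k+r^{0.9})$. So $u$ is bounded, and at $t=1$ its limits at the origin are $\pm\lambda(1)\ne0$.

The boundary points $\sigma=\pm1$ are joined in the fluid by a path of length $O(w)$, and their velocities differ by $2k\lambda+O(w^{0.9})$. This gives the lower bound for $\nabla u$. Finally, on $|\sigma|\le\sqrt w$ the tangent turns by nearly $\pi$ along an arc of length $O(w^2)$. This gives the lower bound for the curvature. ∎

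## Appendix A. Results on the linear system

### A.1 Proof of Lemma 4.1

Existence and uniqueness at a fixed time follow from Korn's inequality and the surjectivity of the divergence. The issue is uniformity.

**The case $X=z$.** Testing with $iz$ gives $|\Pi(u)|\lesssim\sum rs^2\|F\|_{\mathcal A}$, so we may include $\Pi(u)\Pi$ in $F$. The stress minus the corresponding part of $F$ is divergence free and has zero normal trace. It is therefore given by a potential $A\in H_0^1$. With $\varphi=u+A$,

$$\varphi_{\bar z}=F_1,\qquad A_z=\operatorname{Re}\varphi_z+F_2=-p/2+F_3,\qquad rs^2|F_i|\lesssim|F| .$$

Let $\mathcal C$ be convolution in $\zeta$ with $e^{-\zeta^2}/(\pi\zeta)$, which inverts $\partial_{\bar\zeta}$, and let $\mathcal R=\partial_\zeta\mathcal C$. Let $\mathcal P$ be the Bergman projection. In the variable $\zeta$ its kernel is $-1/(4\pi\sinh^2((\zeta-\bar\zeta')/2))$.

Both $\mathcal R$ and $\mathcal P$ are bounded on $L^2$ and have kernels $O(|\zeta-\zeta'|^{-2})$. Along the strip the kernel of $\mathcal R$ has Gaussian decay, and that of $\mathcal P$ is $O(e^{-|\sigma-\sigma'|})$. Consider a product of bounded multipliers, at most one factor $\mathcal P$, and at most two factors $\mathcal R$ or $\bar{\mathcal R}$. It maps $L^2(\mathcal A')$ to $L^2(\mathcal A)$ with norm $O(G(\mathcal A,\mathcal A'))$. The exponent $9/10$ absorbs the logarithms produced by composition near the tips.

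Write $\varphi=\mathcal C(\overline{z'}F_1)+\varphi_1$. Then $q=d\varphi_1/dz$ is holomorphic and even, and $A_z=\operatorname{Re}q+F_4$, where $F_4$ involves one factor $\mathcal R$. Since $A\in H^1_0$, the function $A_z$ is orthogonal to the holomorphic functions. Hence

$$q+\mathcal P\bar q=-2\mathcal PF_4.\tag{A.1}$$

For even holomorphic $f$, the residue theorem gives

$$\int f\,dx=\frac1{2i}\oint fS\,dz=c_1f(\zeta_+)+c_0f(i\pi/2),\qquad|c_0|\lesssim aw^2 .$$

Let $K$ be the reproducing kernel at $i\pi/2$, which satisfies $|K|\lesssim1/(r^2s)$. Applying the last identity to $qf$ and to $f$, we find

$$\mathcal P\bar q=\overline{q(\zeta_+)}+\overline{c_0\big(q(i\pi/2)-q(\zeta_+)\big)}\,K .$$

Subtract a rotation from $u$ so that $q(\zeta_+)$ is real. Evaluating (A.1) at $\zeta_+$ and at $i\pi/2$ bounds $|q(\zeta_+)|$ and $w|q(i\pi/2)|$ by the right side of (4.2) for the corresponding patches. Since $-\log G$ satisfies the triangle inequality, $q$ obeys (4.2). So do $p$, $\nabla\varphi$, $A_\zeta$ and $A_{\bar\zeta}=\bar{\mathcal R}A_\zeta$. The subtracted rotation is controlled by $\Pi(u)$.

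**General $X$.** After division by $e^{\Gamma_0}$, the coefficients differ from those of $z$ by $o(1)r^{1/2}$. The sum of this over all patches is $o(1)$. A Neumann series and the triangle inequality for $-\log G$ give (4.2).

**Derivatives.** The weights $\varpi\omega_js^{\delta_j}$ vary more slowly than $1/G$, by a positive power. Schur's test thus gives the weighted $L^2$ estimate for each $j$. Apply it to the equation differentiated by $Z^j$. The commutators are $o(1)\|\nabla\mathbf u\|_\varpi$ by Lemma 3.1.

For space derivatives we use local regularity for the Stokes system with traction boundary conditions [1]. With body force $f$, it bounds $\|\nabla\mathbf u\|_{H^i}$ on a patch by

$$\|F\|_{H^i}+\|r^2s^4f\|_{H^{i-1}}+\|\nabla\mathbf u\|_{L^2}\tag{A.2}$$

on a slightly larger set.

Finally, $(P_+\Theta)_z=\mathcal P\Theta_z$, and $P_+\Theta+P_-\Theta$ is the harmonic extension of $\Theta$. The same argument, with Laplace's equation, proves the last assertion. ∎

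### A.2 Proof of Lemma 4.2

**The residual.** Let $c=\lambda e^{-\Gamma}$. The functions $e^\Gamma\varphi^c$, $e^\Gamma A^c$, $p^c$ would solve (2.5) for $X$ if $\nabla\Gamma$ and $\nabla\xi_1$ vanished. Multiplied by $rs^2$, the defect is $k$ times a combination of $\nabla\xi_1/(rs)$ and $\nabla\Gamma/s$ with coefficients of size $1$, plus products covered by Lemma 3.1. Removing $(1-\chi(\sigma))\kappa^cb$ adds a term of size $kaw/r$ in $|\sigma|\ge1$. The cutoff adds a term of size $k$ in $1/4\le r\le1/2$.

The potential $e^\Gamma A^c$ equals $\mp i\pi\lambda k/2$ on the two boundary lines. Integration by parts therefore turns the stress it generates into a force located in $1/4\le r\le1/2$, of total $2\pi k\lambda$ on the upper side. By Poincaré's inequality, this force is $4\pi k\lambda\cdot\langle y\rangle$ plus a datum of size $k$.

This describes $F^\lambda$. Its bounds follow from (4.1) and Lemma 3.1, because every term carries a factor $k$.

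In $Z^jW^\lambda$, the derivatives of $U$ are $O(k^{9/10}\ell+L^Cw/r)$. The terms of highest order are $kZ^{m+1}\Gamma$ and $ka^{(m+1)}w/r$. Their norms on a patch are $O(k\rho^{-4/5})$, and the passage to $L^2(dx)$ gains a factor $r$.

**The trace.** Now let $c=\lambda e^{-\Gamma_0}$ and work with the position $z+\xi$. Since $A^c$ is constant along the boundary and $A_z^c=\operatorname{Re}\varphi^c_z$, we have there

$$2\chi(4r)\,\xi\cdot\nabla_zA^c=-\Theta .$$

Let $(\dot\varphi,\dot A,\dot p)$ be the solution (2.6) with $\varphi_1=P_+\Theta$ and $\psi_1=-\overline{P_-\Theta}$, so that $2\dot A=\Theta$ on the boundary. On $r\le1/2$ its gradients have $\|\cdot\|_V$ norm at most $C_\varepsilon\varepsilon_1$, by Lemma 4.1. The second derivative of $\dot\varphi$ that occurs in $\nabla\dot A$ is multiplied by $z-\bar S$, which vanishes on the boundary. Cauchy's estimates therefore control it.

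Consider the triple

$$(\varphi^c,A^c,p^c)+\xi\cdot\nabla_z(\varphi^c,A^c,p^c)+(\dot\varphi,\dot A,\dot p).$$

For $r\le1/4$, its potential has the same boundary values as $A^c$. The first two terms are the Taylor polynomial of the sliding flow evaluated at $z+\xi$. So the defect in (2.5) for $z+\xi$ is quadratic, and its $\|\cdot\|_{r^{1/2}V}$ norm is at most $C_\varepsilon\varepsilon_1^2$ by Lemma 3.1.

Cut the triple off at $r\approx1/4$ as before. The new errors carry a factor $k$. The result differs from $e^{-\Gamma_0}(W^\lambda-\mathcal SF^\lambda)$ by the response to these errors, whose trace is negligible. Its own boundary velocity is $cU+\kappa^cb+\mathcal K^c\xi+\dot\kappa b$, up to cutoff errors. The term $\dot\kappa b$ contains the factor $\tilde a$ and is negligible. ∎

### A.3 Proof of Proposition 4.3

**Step 1: body forces.** Poincaré's inequality along the chain gives

$$\int f\cdot y\,dx=2\Big(\int_{\sigma>0}f\,dx\Big)\cdot\langle y\rangle+\int F_f\cdot\nabla y,\qquad\|F_f\|_{\mathcal A}\lesssim\sum_{r's'\lesssim rs}r's'^2\|f\|_{L^2(\mathcal A',dx)}.\tag{A.3}$$

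Hence $\mathbf v'=\mathcal S(F_{f-Zv}-F^\mu+\Pi(v)\Pi)$. By (4.2) and Lemma 3.1,

$$\|\nabla\mathbf v'\|_{\mathcal A}\lesssim r\ell^{1/2}s^{0.9}\big(\|f-Zv\|_{L^2(dx)}+\|v\|_{L^2(dx)}\big)+o(1)r^{0.9}s^{0.7+\eta}|\mu|.\tag{A.4}$$

Applying $\langle\cdot\rangle$ to the definition of $v'$ gives $|\mu|\lesssim\|f-Zv\|_{L^2(dx)}+\|v\|_{L^2(dx)}+\sum\|F\|_{\mathcal A}$.

Lemma 4.1 also implies Korn's inequality for odd divergence free fields, with a uniform constant. The mean of a field on a patch is $O(\ell^{1/2})$ times its $H^1$ norm, so $H^1\subset L^4(dx)$ uniformly.

**Step 2: splitting and lifting.** In this subsection $n\ge1$ is a dyadic index and $t_n=2^{-n}$. Split $f$ and $F$ smoothly into pieces $f_n,F_n$ supported where $\rho\approx t_n$. Let $\mathbf v_n,\mu_n,\mathbf v_n'$ be the corresponding solutions, and put

$$d_n(t)=\|s^{-0.7}F_n\|_{L^2}+\varepsilon t_n\|s^{0.3}DF_n\|_{L^2}+t_n^{1/2}\|f_n\|_{L^2(dx)}.$$

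The right side of the proposition dominates the $\ell^2$ norm of the sequence $n^{1/2}t_n^{-1/5}\|d_n\|_{L^2_t}$. Since $a_*$ is nonincreasing, $\mathbf v_n(t)=0$ unless $a_*(t)\lesssim t_n$.

Let $\mathbf u=\mathcal SF_n$. Let $Z_n=Z+\varepsilon\chi_n\mathsf v$, where $\chi_n$ is supported in $\rho\approx t_n$ and equals $1$ on the support of $F_n$. Then $Z_nF_n=\varepsilon DF_n$. Moreover $|Z_nB|\lesssim1/(t_ns)$ on the support of $\chi_n$, and $|Z_nB|\lesssim r^{-1/50}$ elsewhere. Differentiating the equation for $\mathbf u$ along $Z_n$ and using (4.2), we get

$$\|\nabla\mathbf u\|_{\mathcal A}+t_ns\|\nabla Z_n\mathbf u\|_{\mathcal A}\lesssim d_n\,s^{0.7}\min(r/r_n,r_n/r).$$

Here $r_n\lesssim t_n$ is the size of $r$ on the support of $F_n$.

Far from the bridge, $u$ is close to the constants $\pm\langle u\rangle$, which we now remove. On $\sigma>0$ multiply the stream function of the constant field $\langle u\rangle$ by $1-\chi(|x|/t_n)$. Call the resulting odd divergence free field $u_\infty$; for bounded $n$ take $u_\infty=0$. Summing the last estimate along the chain gives

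$$\|u-u_\infty\|_{H^1}+\|Z(u-u_\infty)\|_{L^{4/3}(dx)}+n^{-1/2}\|Z(u-u_\infty)\|_{L^2(dx)}\lesssim d_n .$$

The pair $\tilde{\mathbf v}=\mathbf v_n-\mathbf u+(u_\infty,0)$ is divergence free. It solves (4.4) with $\tilde f=f_n-Z(u-u_\infty)+\Pi(u)\Pi$ and with the stress $\tilde F=2\mathbb Du_\infty$. These satisfy

$$\|\tilde f\|_{L^{4/3}(dx)}+t_n^{1/2}\|\tilde f\|_{L^2(dx)}+\|\tilde F\|_{L^2}+t_n\|Z\tilde F\|_{L^2}\lesssim d_n .$$

**Step 3: energy estimates.** Let $J$ be the area form of $X$. The function $ZJ/J$ is bounded in $L^4(dx)$. Testing with $\tilde{\mathbf v}$ and using Gronwall's lemma therefore gives $\|\tilde v\|_{L^2_tH^1}\lesssim\|d_n\|_{L^2_t}$.

Now test with $Z\tilde{\mathbf v}$, and integrate the term with $\tilde F$ by parts in time. Since $\sup_t\|\tilde F\|^2\lesssim t_n^{-1}\|d_n\|^2_{L^2_t}$, we obtain

$$\|Z\tilde v\|^2_{L^2(dx\,dt)}\lesssim t_n^{-1}\|d_n\|_{L^2_t}^2+\iint|ZB||\nabla\tilde{\mathbf v}|^2 .$$

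Here $|ZB|\lesssim o(1)+L^{1.1}w/r+w^{0.98}/s$. Decompose $\tilde{\mathbf v}$ as in Step 1 and treat the three parts separately.

- The part $\mathbf W^{\tilde\mu}$ has gradient $O(ks|\tilde\mu|)$ and contributes $o(1)|\tilde\mu|^2$.
- The part $\tilde{\mathbf v}'$ contributes $o(1)(\|\tilde f-Z\tilde v\|^2+\|\tilde v\|^2+|\tilde\mu|^2)$, by (A.4).
- The part $\mathcal S\tilde F$ contributes $O(t_n^{-1}d_n^2)$.

The terms containing $Z\tilde v$ are absorbed on the left. Thus the function

$$e_n(t)=d_n+\|\tilde v\|_{H^1}+t_n^{1/2}\big(\|Z\tilde v\|_{L^2(dx)}+\|Zv_n\|_{L^2(dx)}\big)$$

satisfies $\|e_n\|_{L^2_t}\lesssim\|d_n\|_{L^2_t}$.

**Step 4: the force.** At times with $w\lesssim h$, let $\langle\cdot\rangle_h$ be a $Z$-invariant mean over $\{r\approx\sqrt h,\ \sigma>0\}$. There $U\ge1/3$. So the map $\mu\mapsto\langle W^\mu\rangle_h$ has a uniformly bounded inverse, and its time derivative is $O(\log(2/h))$. By (A.4),

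$$\langle W^{\mu_n}\rangle_h=\langle\tilde v-u_\infty\rangle_h+O\big((h/t_n)^{1/2}\log^{1/2}(2/h)\,e_n\big)+o(1)h^{0.45}|\mu_n| .$$

The choice $h=t_n$ gives $|\mu_n|\lesssim n^{1/2}e_n$. For $h\le t_n$, the first term on the right has time derivative $O((ht_n)^{-1/2}e_n)$.

If $a_*(t)\le h$ and $|t-t'|\le h$, then $w(t')\lesssim h$, because $|L'|\lesssim L^{1.1}$. Consequently, for every $h$,

$$\Big(h^{-1}\iint_{|t-t'|\le h,\ a_*(t)\le h}|\mu_n(t)-\mu_n(t')|^2\Big)^{1/2}\lesssim n^{1/2}\min(1,h/t_n)^{1/3}\|d_n\|_{L_t^2}.$$

Since $0<1/5<1/3$, Schur's test gives the bounds for $\|\mu\|_{L^2}$ and $[\mu]$.

**Step 5: the remainder.** Put $r_1=t_n^{3/5}$. By (A.4),

$$\|\nabla\mathbf v_n'\|_{\mathcal A}\lesssim r^{0.9}s^{0.7+\eta}t_n^{-1/2}e_n .\tag{A.5}$$

This is enough for bounded $n$. For large $n$ we use it where $r\lesssim r_1$, and claim that $\|\nabla\mathbf v'_n\|_{\mathcal A}\lesssim n^{1/2}e_n$ where $r\ge r_1$. For the velocity this follows from Steps 3 and 4.

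For the pressure $p_n$, take an even function $\phi$ supported in one patch with $r\ge2r_1$ and normalized in $L^2(dx)$. Solve $\Delta_zq=\phi$ with $q=0$ on $\partial\Sigma$. The Green function of the strip decays like $e^{-|\sigma-\sigma'|}$, so $q$ has $H^2$ norm $O(r)$ on each patch.

Test the equation for $\mathbf v_n$ with $y=\nabla_x\tilde q$, where $\tilde q=(1-\chi(r/r_1))q$. The data vanish on the support of $y$, and $\|\nabla y\|_{L^2}\lesssim n^{1/2}$. The inertial term is $-\int\tilde q\operatorname{div}Zv_n\,dx=O(e_n)$, because $\operatorname{div}v_n=0$ there. Finally, $\operatorname{div}y-\phi$ has norm $O(1)$ where $r\approx r_1$, and norm $o(1)r^{1/2}$ on the other patches, apart from the constant factor $|e^{\Gamma_0}|^{-2}$. Taking the supremum over patches, we find

$$\sup_{r\ge r_1}\|p_n\|_{L^2(\mathcal A,dx)}\lesssim n^{1/2}e_n+\|p_n\|_{L^2(r\approx r_1,\,dx)}\lesssim n^{1/2}e_n,$$

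where the last step uses (A.5). This proves the claim.

Since $1/V\lesssim\ell$, the two bounds give $\|\nabla\mathbf v_n'/(V\omega)\|_{L^2}\lesssim n^2t_n^{-3/25}\|d_n\|_{L^2_t}$. This is summable in $n$, because $3/25<1/5$. ∎

### A.4 Transport away from the tips

**Lemma A.1.** *There is a linear operator $\mathcal T$, defined on boundary functions supported in $|t|<2$, with $D\mathcal TF=F$ and $|\mathcal TF|_{\rho s\varpi}\lesssim|F|_\varpi$ for $\varpi=V^2s$ and $\varpi=1/s$. If $\nu$ is supported in $\{|\theta|\le\varepsilon,\ |t|<2\}$ and vanishes at $\sigma=0$, then $\mathcal TD\nu=\nu$.*

*Proof.* Split $F$ with the cutoff $\chi(\theta/10\varepsilon)$. Integrate the part supported in $|\theta|\ge10\varepsilon$ along $D$, forwards from $t=-2$. The characteristics move a distance $O(\varepsilon)$, the weights along them are comparable, and the integration gains the factor $\varepsilon\lesssim\rho$.

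For the other part, which we again call $F$, set

$$\mathcal TF(\theta,t)=\int_0^\theta F\big(\theta',t-(\theta-\theta')/\varepsilon\big)\,d\theta' .$$

For $t\in I$ this is supported in $|\theta|\le24\varepsilon$. The operator commutes with $\partial_t$ at fixed $\theta$, which may replace $Z$ in the norms by Lemma 3.1.

Along a characteristic we may freeze the weights at the time of crossing the tip. Indeed, the passage through $|\theta|\le\sqrt w$ takes time $O(\sqrt w/\varepsilon)$, and elsewhere the weights are comparable to functions of $\theta$ alone. Put $d=\rho s\approx|\theta|+a_*^2$. The weight $W=\varpi\omega_js^{\delta_j}$ is doubling, and $d^{3/10}W$ is nondecreasing up to a constant. So $d^{1/2}W$ grows at least like $d^{1/5}$.

Hardy's inequality on each characteristic now bounds $d^{-1}\mathcal T$ on patchwise $L^2$ with weight $d^{-1/2}W$. Using

$$\partial_\theta\mathcal TF=F(0,t-\theta/\varepsilon)+\mathcal T\partial_\theta F,$$

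it also bounds $d^{-1}\mathcal T$ on patchwise $H^1$ with weight $d^{1/2}W$. Interpolation gives the bound on $H^{1/2}$ with weight $W$.

Higher space derivatives are obtained from $d\,\partial_\theta\mathcal TF=dF-(d/\varepsilon)\partial_t\mathcal TF$. The factor $d/\varepsilon\lesssim s\min(1,\rho/\varepsilon)$ pays for the extra time derivative. ∎

### A.5 Proof of Proposition 4.4

Let $h_1=h-h^0\chi(\sigma)$ and $\nu=\mathcal T\operatorname{Im}(\bar Th_1)$. We look for $\xi_1=T\gamma+i\nu/\bar T$ with $\gamma$ real. The function $\Theta$ of (2.8) then depends only on $\nu$. By (2.2),

$$\Theta=\Theta_1(1+O(r+a)),\qquad\Theta_1=\frac{-4iH}{R-ia},\qquad H=\frac{|R+ia|}{|T|}\,\nu\operatorname{Re}Q^1 .$$

Here $H$ is real and carries a factor $k$. So $\Theta-\Theta_1$ satisfies (3.1), and $P_+(\Theta-\Theta_1)$ is negligible.

An odd holomorphic function is $\cosh\zeta$ times a holomorphic function of $R$ in the upper half plane. Hence

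$$\Psi:=P_+\Theta_1=\frac{\cosh\zeta}{2\pi i}\int_{\mathbb R}\frac{\Theta_1(\sigma')\,d\sigma'}{R'-R},\qquad R'=\sinh\sigma' .$$

Insert the identity

$$\frac{R-ia}{(R'-ia)(R'-R)}=\frac1{R'-R}-\frac1{R'-ia}$$

and use the Plemelj formula. On the boundary we obtain the basic cancellation

$$\operatorname{Im}\big((R-ia)\Psi\big)+2H=-a\,\mathcal J\cosh\sigma,\qquad\mathcal J:=-\frac2\pi\int_{\mathbb R}\frac{H\,d\sigma}{R^2+a^2}.\tag{A.6}$$

This defines $\mathcal J=\mathcal J[h]$. Everything said about $\Theta$ applies equally to any $\xi$ with $|\xi|_{rs}\le C_M\varepsilon_1$, with $\nu=\operatorname{Im}(\xi\bar T)$.

By Lemma A.1, $Z^jH$ has size $k\omega_js^{\delta_j}|R+ia|$, up to terms of lower time order. The integral for $\mathcal J$ converges because $\delta_j>0$ and $\beta_j<1$. Hence $\|\mathcal J/k\|_{\rm tip}\lesssim|h|_*$.

The point where $R=ia$ lies in the innermost patch, and there

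$$\frac{\Psi}{\cosh\zeta}-\mathcal J=\frac a\pi\int\frac{\Theta_1\,d\sigma'}{R'^2+a^2}.$$

The right side gains the factor $a^{\delta_j}$. So Lemmas 4.1 and 3.2 show that $\Psi_1=\Psi-\mathcal J\chi(\sigma)$ satisfies $|\Psi_1|_V\lesssim|h|_*$. Because of the factor $k$, also $|\Psi_1|_1=o(1)|h|_*$.

Set $\gamma=\mathcal T\big(\chi(t)\operatorname{Re}((h_1+\Psi_1)/T)\big)$. We have the identity

$$D\xi_1-\frac{DT}T\,\xi_1=TD\gamma+\frac i{\bar T}\Big(D\nu-2\nu\operatorname{Re}\frac{DT}T\Big).$$

With Lemma A.1 it gives the bounds on $\xi_1$ and $D\xi_1$. By Lemma 3.3, we may replace $DT/T$ by $i+Q^1$ at the cost of a negligible term. For $|t|\le1$ we then get

$$D\xi_1-i\xi_1-\mathcal K^1\xi_1=h_1-\mathcal J\chi(\sigma)-\frac i{\bar T}\Big[\operatorname{Im}(\bar T\Psi_1)+2\nu\operatorname{Re}Q^1\Big]+\text{negligible}.$$

For $r\ge1/8$ the bracket is $o(\varepsilon_1)$. For $r\le1/4$, by (A.6), the bracket divided by $|T|$ equals

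$$-a\mathcal J\,\frac{\cosh\sigma-\chi(\sigma)}{|R+ia|}+O(r+a)\Psi_1 .$$

Both terms satisfy (3.1). This proves (4.5). ∎

## Appendix B. Proofs of the fixed point estimates

### B.1 Proof of Proposition 5.1

**Reduction to a linear equation.** Put

$$\mathcal L\Gamma=-\Gamma U-zD\Gamma+\mathcal K^1\big((\Gamma-\Gamma_0)z\big).$$

Insert $X=e^\Gamma(z+\xi_1)$ into (5.1) with $e=E=0$, and divide by $e^\Gamma$. The result is

$$D\xi_1-i\xi_1-\mathcal K^1\xi_1=h_*+g+U\log\lambda+\mathcal L\Gamma,\tag{B.1}$$

up to the following terms:

- $\xi_1D\Gamma$;
- the part of $(\lambda e^{-\Gamma}-1)U$ that is at least quadratic in $\log\lambda-\Gamma$;
- products of $c-1$ or $e^{\Gamma_0-\Gamma}-1$ with $\kappa b$, $\mathcal K\xi$ or $g$;
- $\mathcal K^1$ applied to the quadratic expression $\xi-\xi_1-(\Gamma-\Gamma_0)z$.

Under (4.1) and (B.2) below, all of these are negligible by Lemmas 3.1 and 4.1.

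**The frame.** Let $\phi$ be a mollifier supported in $[-1/2,1/2]$, and let $\chi_M=\chi(\rho/(2Ma_*))$. We take

$$\Gamma=\Gamma^\flat+ia\chi(\sigma)+\Gamma^\alpha,\qquad\Gamma^\flat=\chi(\rho/\varepsilon)\int\phi(y)\log\lambda(t-\rho y/\varepsilon)\,dy,\qquad\Gamma^\alpha=\alpha(t)\big(i\chi_M-M^2\chi(\sigma)\big).$$

The real function $\alpha$ is the tilt, and it will be chosen below.

Consider a patch with $\rho\approx\varepsilon h$ and $h\le1$. There $Z^j(\Gamma^\flat-\log\lambda)$, $\nabla Z^j\Gamma^\flat$, $hZ^{j+1}\Gamma^\flat$ and their space derivatives are convolutions of $(\log\lambda)^{(j)}$ with kernels of width $h$ and mean zero. This holds up to terms in which $Z$ falls on $\rho$, which Lemma 3.1 covers.

For $j<m$ these convolutions have norm $O(h\|\lambda-1\|_{H^m})$. For $j=m$ they are controlled by the corresponding term of $[\lambda^{(m)}]$. On this patch $\omega_j\approx\varepsilon^{1/5}h^{\beta_j}$. Near the tips all these functions are smooth and even in $\sigma$.

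Summing over patches, we find that the norms of $\Gamma^\flat$ in (4.1) are $O(\varepsilon^{3/10}\varepsilon_1)$, and that

$$\|\log\lambda-\Gamma^\flat_0\|_{\rm tip}+|U\log\lambda+\mathcal L\Gamma^\flat|_*\lesssim\varepsilon^{-1/5}\|\lambda-1\|_{\mathcal H}\le\varepsilon^{3/10}\varepsilon_1.\tag{B.2}$$

With Lemma 3.3, the function

$$h_Y=\chi(t)\big[h_*+g+U\log\lambda+\mathcal L(\Gamma^\flat+ia\chi(\sigma))\big]$$

therefore satisfies $|h_Y|_*\lesssim\varepsilon_1$, with a constant independent of $M$.

**The effect of the tilt.** Suppose that $\alpha$ is supported in $|t|<2$ and

$$\|\alpha\|_{\rm tip}+M^2\|a_*\alpha'/\varepsilon\|_{\rm tip}\lesssim\varepsilon_1.\tag{B.3}$$

We claim that

$$\operatorname{Re}(\mathcal L\Gamma^\alpha)^0+\mathcal J[\mathcal L\Gamma^\alpha]=M^2w\alpha'/\varepsilon+C_*k\alpha+e_2,\qquad\|e_2/k\|_{\rm tip}\lesssim M^{-1/5}\varepsilon_1,\tag{B.4}$$

where

$$C_*=\frac2\pi\int_{\mathbb R}\frac{\sigma\cosh\sigma-\sinh\sigma}{\sigma\sinh^2\sigma}\,d\sigma>0 .$$

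Take first the real part $-M^2\alpha\chi(\sigma)$ of $\Gamma^\alpha$. The associated displacement is tangential up to $O(r+a)$ and vanishes near the tip. So, up to a term of norm $o(\varepsilon_1)$, the source it produces is real, smooth in $\sigma$, and has tip value $M^2w\alpha'/\varepsilon$.

For $|\sigma|\le2$ we have $\operatorname{Im}T=O(ak)$. For $|\sigma|\ge2$ the source carries a factor $k$, and $\operatorname{Im}T=O(r+a)|T|$. Hence $|\operatorname{Im}(\bar Th_1)|_{V^2s}=o(\varepsilon_1)$ for this source, and its contribution to $\|\mathcal J/k\|_{\rm tip}$ is $o(\varepsilon_1)$.

For the imaginary part of $\Gamma^\alpha$,

$$\mathcal L(i\alpha\chi_M)=-i\alpha\chi_MU-izD(\alpha\chi_M)+\mathcal K^1\big(i\alpha(\chi_M-1)z\big).$$

Where $\chi_M\ne1$, the weights $\omega_j$ exceed their tip values by a factor of at least $M^{1/5}$. Where $\chi_M\neq0$, we have $\rho\lesssim Ma_*$. So the last two terms have $|\cdot|_*$ norm

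$$\lesssim M^{-1/5}\|\alpha\|_{\rm tip}+M\|a_*\alpha'/\varepsilon\|_{\rm tip}\lesssim M^{-1/5}\varepsilon_1 .$$

For the first term, $\nu$ solves $D\nu=-\alpha\chi_MU\operatorname{Re}T$. Compare it with

$$\nu_s=-\alpha\chi_M\,kw(\sigma\cosh\sigma-\sinh\sigma).$$

Since $\partial_\theta=(1+O(r))\,U\partial_\sigma/(wR)$, the function $\nu_s$ solves the same equation, up to $O(r+a)$ factors and a term containing $D(\alpha\chi_M)$. That term is estimated as above. By Lemma A.1 we may therefore replace $\nu$ by $\nu_s$, with error $O(M^{-1/5}\varepsilon_1)$.

For $\nu_s$ we have $H=\nu_sR^2/(w\sigma(R^2+a^2))$, up to $O(r+a)$ factors. Then (A.6) gives $\mathcal J=k\alpha\,(C_*+O(M^{-1})+O(a^{1/2}))$. This proves (B.4).

**Choice of the tilt.** Let $\alpha=\chi(t)\tilde\alpha$, where

$$M^2w\tilde\alpha'/\varepsilon+C_*k\tilde\alpha=-\chi(t)\big(\operatorname{Re}h_Y^0+\mathcal J[h_Y]\big),\qquad\tilde\alpha(-2)=0 .$$

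Lemma 3.4 gives (B.3). Apply Proposition 4.4 to $h=h_Y+\mathcal L\Gamma^\alpha$, and extend $\xi_1$ by Lemma 3.2. The resulting $X$ is admissible.

For $|t|\le1$ we have $\operatorname{Re}h^0+\mathcal J[h]=e_2$. So (4.5) and (B.1) give (5.1), with $E=\operatorname{Im}h^0$ and $e=e_2\chi(\sigma)+\text{negligible}$. Since $e_2$ is real, $\operatorname{Im}e^0=o(1)w$.

**Computation of $E$.** The terms containing $U$ vanish at the tip. By Appendix A.5, the tip value of $\mathcal K^1((\Gamma-\Gamma_0)z)$ is real, up to a negligible term. Lemma 3.3 therefore gives

$$E=w-2ka+\operatorname{Im}g^0-w\,(\operatorname{Im}\Gamma^\flat_0+a+\alpha)'/\varepsilon+\text{negligible}.$$

This is (5.2), with $e_1=-w(\operatorname{Im}\Gamma_0^\flat+a_*+\alpha)'/\varepsilon+\text{negligible}$. By the bounds on $\Gamma^\flat$ and (B.3), $\|e_1/k\|_{\rm tip}\lesssim(\varepsilon^{3/10}+M^{-2})\varepsilon_1$. The first derivatives occurring in $e_1$ are at most $C_\varepsilon\varepsilon_1$ pointwise, so $e_1=o(1)w$. ∎

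### B.2 Proof of Proposition 5.2

**The forcing.** Let $p_*=\frac\varepsilon2(1-\chi(r/\sqrt w))(|z_\natural-i|^2-1)$ for $\sigma>0$, extended evenly. This is the centrifugal pressure of the discs, and it vanishes on $\partial\Sigma$. Put $f_0=N+\nabla_xp_*$. We claim that

$$\sum_{i+j\le m}\big\|r^{\eta^3}\nabla^i\big(J^{-1}Z^j(Jf_0)\big)\big\|_{L^2(dx\,dt)}\le C_M\varepsilon^{3/4}\varepsilon_1.\tag{B.5}$$

On the upper disc, $i\varepsilon(iz_\natural+1)$ cancels the gradient of $\frac\varepsilon2|z_\natural-i|^2$. The remaining terms are of three kinds.

- Terms that carry a factor $k$, or are bounded by powers of $L$ and supported in $r\lesssim\sqrt w$. These are $o(\varepsilon_1)$. The most singular is $\varepsilon u\cdot\nabla_xW^\lambda$, of size $\varepsilon k/r$.
- Terms equal to $\varepsilon$ times an expression that is linear, up to products, in $X-z$, $\lambda-1$ and $\hat v$. These are at most $C_M\varepsilon\cdot\varepsilon^{-1/4}\varepsilon_1$.
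- The term $ZX\cdot\nabla_x\hat v$, which is $o(\varepsilon_1)$.

In each case $Z^{m+1}X$ is controlled by (4.1), through $Z=\varepsilon(D-\mathsf v)$. This proves (B.5).

**The decomposition.** Let $f=\chi'(t)U-\chi(t)f_0-Zv$, and define $\hat\lambda=\chi(t)+\mu$ by $2\pi k\hat\lambda=\int_{\sigma>0}f\,dx$. Put

$$\mathbf v^\sharp=(v,\,p-\chi(t)p_*)-\mathbf W^{\hat\lambda},\qquad\mathbf v^f=\mathbf v^\sharp+\mathcal SF^{\hat\lambda},\qquad\mathcal N=\|\mu\|_{\mathcal H}+\|\nabla\mathbf v^f\|_V .$$

The quantity $\mathcal N$ is finite because everything is smooth. By (5.3) and Lemma 4.2,

$$\mathcal B(\mathbf v^\sharp,\mathbf y)+4\pi k\hat\lambda\cdot\langle y\rangle+\int F^{\hat\lambda}\cdot\nabla\mathbf y=\int f\cdot y\,dx.\tag{B.6}$$

Lemmas 4.1 and 4.2 give

$$\|\nabla\mathcal SF^{\hat\lambda}\|_V\le C_M\varepsilon_1+o(1)\mathcal N,\qquad\|\nabla\mathcal SF^{\hat\lambda}\|_1\le o(\varepsilon_1)+o(1)\mathcal N.\tag{B.7}$$

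We shall prove that $\mathcal N\lesssim\mathcal D$, where $\mathcal D=C_M\varepsilon^{3/4}\varepsilon_1+o(1)\mathcal N$.

**Time derivatives.** Apply $Z^j$ to (B.6), for $j\le m$. The pair $\mathbf v_j=\mathbf W^{\mu^{(j)}}+Z^j\mathbf v^\sharp$ solves (4.4) with

$$F_j=-[Z^j,B]\nabla\mathbf v^\sharp-\big(Z^jF^{\hat\lambda}-F^{\mu^{(j)}}\big).$$

The body force $f_j$ is $Zv_j+J^{-1}Z^j(Jf)$ plus the force representing $-4\pi\big((k\hat\lambda)^{(j)}-k\mu^{(j)}\big)\cdot\langle y\rangle$. Differentiating the definition of $\hat\lambda$ shows that the function called $\mu$ in Proposition 4.3 is exactly $\mu^{(j)}$.

In $f_j$ the terms $\mu^{(j+1)}$ and $Z^{j+1}v^\sharp$ cancel, and so does $\chi^{(j+1)}U$. By (B.5) and Lemma 4.2, $\|r^{\eta^3}f_j\|_{L^2(dx\,dt)}\lesssim\mathcal D$.

The datum $F_j$ contains at most $m-1$ time derivatives of $\mu$ and of $\nabla\mathbf v^\sharp$. We may therefore apply $\varepsilon\rho sD=\rho sZ+O(\varepsilon)\nabla$ to these factors and stay within our norms. The factor $\rho s$ pays for the extra time derivative. The other factors are controlled, together with their $D$ derivatives, by (4.1) and Lemma 4.2. The spare power of $r$ in Lemma 3.1 absorbs $\ell^{1/2}$. So the norm of $F_j$ in Proposition 4.3 is $o(\varepsilon_1)+o(1)\mathcal N$.

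Differentiating the equation for $\mathcal SF^{\hat\lambda}$, we see that $Z^j\mathbf v^\sharp-\mathcal SF_j$ differs from $Z^j\mathbf v^f$ by $\mathcal S\big([Z^j,B]\nabla\mathbf v^f-F^{\mu^{(j)}}\big)$. This difference is $o(1)\mathcal N$. Proposition 4.3 therefore gives

$$\|\mu\|_{\mathcal H}+\sum_{j\le m}\Big\|\frac{Z^j\nabla\mathbf v^f}{V\omega_ms^{\delta_m}}\Big\|_{L^2}\lesssim\mathcal D.\tag{B.8}$$

**The remaining weights and space derivatives.** By (A.3), $\mathbf v^f=\mathcal S(F_f+\Pi(v)\Pi)$.

Let $j<m$. Then $Zv_j$ differs from $v_{j+1}$ by $o(1)\mathcal N$, so (B.7) and (B.8) give $\|Zv_j\|_{L^2(dx\,dt)}\lesssim\mathcal D$. Hence $r^{\eta^3}J^{-1}Z^j(Jf)$ is $O(\mathcal D)$ in $L^2(dx\,dt)$. By (A.3) the corresponding datum has weight $r^{1-\eta^3}s^2$. This is smaller than $V\omega_js^{\delta_j}$ by a positive power. So (4.2) improves the weight in (B.8) to $V\omega_js^{\delta_j}$.

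Higher space derivatives follow from (A.2), by induction on their number. The body force contributes $r^2s^4\nabla^iZ^{j+1}v$, which has two space derivatives fewer than the term being estimated. The factor $r^2s^4$ pays for the extra time derivative, and for the use of the second bound in (B.7).

We conclude that $\mathcal N\lesssim\mathcal D$, and hence $\mathcal N\le C_M\varepsilon^{3/4}\varepsilon_1$. With (B.7), this gives $\|\nabla\mathbf v^\sharp\|_V\le C_M\varepsilon_1$, which includes the bound on the pressure. Formula (4.3) gives (5.4), with $g^\sharp=e^{-\Gamma_0}v^f+\text{negligible}$. Lemma 3.2 then bounds $|g^\sharp|_*$.

**The pointwise bound.** Fix a time. The term $\varepsilon u\cdot\nabla_xW^\lambda$ has $L^2(dx)$ norm $O(\varepsilon ks)$ on each patch, and there are $O(1/k)$ patches. By Lemma 3.1, every other term of $f$ has norm $O(\varepsilon(rs)^{1/2})$ on each patch. Therefore

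$$\sum_{\mathcal A}\|f\|_{L^2(\mathcal A,dx)}\lesssim\varepsilon .$$

By (A.3), $\sum\|F_f\|_{\mathcal A}/(rs)\lesssim\varepsilon$. Then (4.2) gives $\|\nabla\mathbf v^f\|_{\mathcal A}\lesssim\varepsilon rs^{0.9}$. Using (A.2), oddness, and summation along the chain, we obtain $|v^f|\lesssim\varepsilon r$. Hence $|g^\sharp|\lesssim\varepsilon r$. ∎
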